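\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HF}{{\rm HF}}
\newcommand{\HFB}{{\rm HFB}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fe}{\mathfrak e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title[The critical mass up to one particle]{The Hartree--Fock Theory Determines the Critical Mass of Neutron Stars up to One Particle}
\author{Claude}
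\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the many-body Schr\"odinger theory of self-gravitating relativistic fermions with the Hartree--Fock (HF) theory. For every small gravitational constant, we prove that the largest stable particle numbers of the two theories differ by at most one. They are equal outside a set of constants of density zero at the origin, and on this set they do differ. More precisely, the critical coupling constants for $N$ particles differ by a quantity of order $N^{-2}$, up to logarithms. Below the critical mass, the error of the HF approximation to the total ground-state energy tends to zero as $N\to\infty$. The same upper bounds hold for the effect of pairing in the Hartree--Fock--Bogoliubov theory.
\end{abstract}

\maketitle

\section{Introduction}

A cold star made of $N$ spinless fermions of mass $m\ge0$ is modeled by the Hamiltonian
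\[
H_N=\sum_{j=1}^N\Big(\sqrt{p_j^2+m^2}-m\Big)-\kappa W,\qquad W=\sum_{i<j}\frac1{|x_i-x_j|},\quad p=-i\nabla,
\]
on $\bigwedge^NL^2(\R^3)$. Put $T=\sum_j|p_j|$. By scaling, $H_N$ is bounded from below if and only if
\[
\kappa\le\kappa_N:=\inf_\Psi\frac{\la\Psi,T\Psi\ra}{\la\Psi,W\Psi\ra}.
\]
The {\em critical mass} $N_\kappa=\max\{N:\kappa\le\kappa_N\}$ is the exact quantum version of Chandrasekhar's limit \cite{Ch}. Following Lieb and Thirring \cite{LT}, Lieb and Yau \cite{LY} proved that $N^{2/3}\kappa_N$ converges to the positive constant predicted by Chandrasekhar. Frank, Hoffmann-Ostenhof, Laptev and Solovej \cite{FHLS} give this convergence with relative error $O(N^{-1/9})$, which locates $N_\kappa$ to within $O(N_\kappa^{8/9})$ particles.

Finer questions have been studied in the {\em Hartree--Fock} (HF) and {\em Hartree--Fock--Bogoliubov} (HFB) theories. With
\[
D(f)=\iint\frac{f(x)f(y)}{|x-y|}\,dx\,dy,\qquad X(A)=\iint\frac{|A(x,y)|^2}{|x-y|}\,dx\,dy,
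\]
the HFB functional is
\[
\cE^\HFB_{m,\kappa}(\gamma,\alpha)=\Tr\big(\sqrt{p^2+m^2}-m\big)\gamma-\frac\kappa2\big(D(\rho_\gamma)-X(\gamma)+X(\alpha)\big).
\]
It is defined on {\em HFB pairs}, that is, for $\Tr(1+|p|)\gamma<\infty$, $\alpha^T=-\alpha$ and $0\le\big(\begin{smallmatrix}\gamma&\alpha\\ \alpha^*&1-\bar\gamma\end{smallmatrix}\big)\le1$; see \cite{BLS}. The HF functional $\cE^\HF_{m,\kappa}$ is its restriction to $\alpha=0$ and $\gamma\in\cP_N$, the projections of rank $N$. Lenzmann and Lewin \cite{LL} constructed minimizers of both functionals below their critical masses $N^\HF_\kappa$ and $\lambda_\kappa^\HFB$. Chen, Guo, Nam and Ou Yang \cite{CGNO} treated the critical masses themselves. They showed that the HF theory is governed by a strictly decreasing sequence of thresholds $\kappa^\HF_N$, at which the star loses one particle at a time.

The reason for studying these theories is the expectation that they describe $H_N$ better than Chandrasekhar's theory does. So far, however, they were known to reproduce $N_\kappa$ only to leading order. In this paper we show that the HF thresholds are accurate on the scale of a single particle.

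\subsection{The critical mass}

Let $\kappa_N^\HF$, respectively $\kappa^\HFB_N$, be the largest $\kappa$ for which $\cE^\HF_{0,\kappa}\ge0$ on $\cP_N$, respectively $\cE^\HFB_{0,\kappa}\ge0$ on the pairs with $\Tr\gamma=N$. Like $\kappa_N$, both are of order $N^{-2/3}$ \cite{CGNO}, and they are the stability thresholds for every $m\ge0$.

\begin{thm}[Critical coupling constants]\label{thm1}
There are $c,C>0$ such that, for all sufficiently large $N$,
\begin{align}
cN^{-2}\le\kappa_N^\HF-\kappa_N&\le CN^{-2}(\log N)^3,\label{main1}\\
0\le\kappa_N^\HF-\kappa_N^\HFB&\le CN^{-2}(\log N)^3,\label{main2}\\
\kappa_N^\HF-\kappa_{N+1}^\HF&\ge cN^{-5/3}.\label{main3}
\end{align}
In particular, $\kappa_{N+1}^\HF<\kappa_N<\kappa_N^\HF$.
\end{thm}

\begin{thm}[The critical mass up to one particle]\label{thm2}
For all sufficiently small $\kappa>0$,
\[
N^\HF_\kappa-1\le N_\kappa\le N_\kappa^\HF\qquad\text{and}\qquad N^\HF_\kappa-1\le\lambda^\HFB_\kappa<N^\HF_\kappa+1.
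\]
Moreover, for small $s>0$ the set $\{\kappa\in(0,s):N_\kappa\ne N_\kappa^\HF\}$ has Lebesgue measure between $cs^{3/2}$ and $Cs^{3/2}|\log s|^3$.
\end{thm}

Thus the HF theory gives exactly the right integer for most $\kappa$, and the error of one particle cannot be removed. In relative terms, the exchange energy is of size $N^{-2/3}$, one particle accounts for $N^{-1}$, and \eqref{main1} says that correlations account for $N^{-4/3}$, up to logarithms. We do not determine the power of the logarithm. The analogy with the electron gas suggests that it is one.

\subsection{The ground-state energy}

Let $I_{m,\kappa}(N)$, $I^\HF_{m,\kappa}(N)$ and $I^\HFB_{m,\kappa}(N)$ be the ground-state energies of the three theories. In the following regime they are of order $mN$.

\begin{thm}[Energy below the critical mass]\label{thm3}
Let $m>0$ and $0<\theta<1/2$. If $N\ge N_\theta$ and $\theta\kappa_N\le\kappa\le(1-\theta)\kappa_N$, then
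\[
0\le I^\HF_{m,\kappa}(N)-I_{m,\kappa}(N)\le C_\theta\,m\,N^{-1/9}(\log N)^3 .
\]
The same holds with $I^\HFB_{m,\kappa}(N)$ in place of $I_{m,\kappa}(N)$.
\end{thm}

The correlation energy of the whole star is therefore much smaller than the rest energy of one particle. We do not expect the exponent $1/9$ to be optimal.

For atoms, Bach \cite{Ba} and Graf and Solovej \cite{GS} proved that the HF error is of lower order than the exchange energy. The correlation energy has been estimated and computed for the homogeneous gas on a torus; see \cite{HPR,BNPSS,CHN} and the references therein. These works concern repulsive interactions, and those on the torus perturb around an explicit Fermi ball. Our interaction is attractive, the problem at $m=0$ is invariant under translations and dilations, and the HF optimizers are neither explicit nor known to be unique.

We therefore do not perturb around a given state. We multiply a many-body eigenvector by the exponential of a quadratic operator, chosen by a maximum principle. This writes the eigenvalue {\em exactly} as an HFB energy plus a fourth-order cumulant, and the cumulant obeys bounds of the kind suggested by second-order perturbation theory (Proposition \ref{prop:G}).

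Two earlier ideas enter here. The first is the state of maximal overlap, which goes back to the Brueckner determinant of quantum chemistry. Parekh \cite{Pa} recently used a pure Gaussian state of maximal overlap to prove variance and Hilbert--Schmidt bounds for quartic Hamiltonians. Our penalized version produces a bounded transformation and bounds weighted by occupation numbers, which we need for the Newton potential. The second is the anticommutator argument for cubic operators, for which we follow Christiansen \cite{Chr}, who attributes it to Bell; see also \cite{HO}. Our one-body estimates are related to \cite{KTZ,CL}, but are proved directly for Lipschitz potentials.

\subsection*{Organization of the proof}
Section \ref{sec2} contains the maximum principle, and Section \ref{sec3} reduces the problem to finite dimensions. In Section \ref{sec4} we compare an HFB pair with a Slater determinant, and in Section \ref{sec5} we estimate the cumulant. The theorems are proved in Section \ref{sec6}.

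\subsection*{Notation and standard tools}
We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm of an operator, $w=|x-y|^{-1}$ for the two-body potential, and $e_k=e^{ik\cdot x}$. We use Kato's inequality $|x|^{-1}\le\frac\pi2|p|$, and the Daubechies \cite{Da} and Hardy--Littlewood--Sobolev inequalities
\begin{equation}\label{DH}
\int\rho_\sigma^{4/3}\le C\Tr|p|\sigma\quad(0\le\sigma\le2),\qquad D(f)\le C\|f\|_{1}^{2/3}\int|f|^{4/3}.
\end{equation}
With $B=B_r(z)$, the Fefferman--de la Llave \cite{FL} and Fourier representations of $w$ are
\begin{equation}\label{FL}
w=\frac1\pi\int_0^\infty\frac{dr}{r^5}\int dz\,1_B\otimes1_B=\frac1{2\pi^2}\int\frac{dk}{|k|^2}\,e_k\otimes e_{-k}.
\end{equation}
For $0\le\sigma\le1$, let $K_\sigma$ have the kernel $\sigma(x,y)/|x-y|$. Since $\|1_B\sigma1_B\|\le\min\{1,Cr^3\|\rho_\sigma\|_\infty\}$, we have
\begin{equation}\label{Kb}
0\le K_\sigma=\frac1{2\pi^2}\int e_k\sigma e_{-k}\frac{dk}{|k|^2}\le C\|\rho_\sigma\|_\infty^{1/3}.
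\end{equation}
Throughout, $N$ is large and $h=N^{-1/3}$.

\section{From many-body eigenvalues to HFB energies}\label{sec2}

In this section $\fh\subset H^1(\R^3)$ is a finite-dimensional space, invariant under complex conjugation, with orthogonal projection $1_\fh$. We fix $L\ge2$ and put $\epsilon=e^{-L}$. All constants are universal.

\begin{prop}[Gaussian localization]\label{prop:G}
Let $E$ be the lowest eigenvalue of the form $H_N$ on $\bigwedge^N\fh$. There are an HFB pair $(\gamma,\alpha)$ on $\fh$ with $\Tr\gamma=N$, and linear functionals $\cC,\cD$ of two-body operators, depending only on their compressions to $\fh\otimes\fh$, such that
\begin{equation}\label{id}
E=\cE^\HFB_{m,\kappa}(\gamma,\alpha)-\frac\kappa2\,\cC(w).
\end{equation}
With $\gamma_+=\gamma+\epsilon1_\fh$ and $\gamma_-=1-\gamma+\epsilon1_\fh$, the following hold.
\begin{enumerate}
\item[(a)] $|\cC(a\otimes b)|\le C[a][b]$, where
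\[
[a]^2=\min\big\{\|a\|_2^2,\ L\Tr(a^*a+aa^*)\gamma_+,\ L\Tr(a^*a+aa^*)\gamma_-\big\}.
\]
\item[(b)] If $Q$ is a projection and $V$ is unchanged by left or right multiplication by $Q\otimes1$ or by $1\otimes Q$, then
\[
|\cC(V)|\le C\min_\pm(\Tr Q\gamma_\pm)^{1/2}\|V\|_2 .
\]
\item[(c)] $|\cC(V)|\le\cD(V)$ for $V\ge0$. For $a,b\ge0$,
\begin{gather*}
\cD(a\otimes b)=\cD(b\otimes a)\le C\Tr a\,\Tr b\gamma,\\
\cD(a\otimes a)\le C(\Tr a\gamma)^2+CL\Tr a^2\gamma_+ .
\end{gather*}
\end{enumerate}
\end{prop}

\begin{proof}
We work in the Fock space over $\fh$. On $\fh\oplus\fh$ define
\[
B(f\oplus f')=a^*(f)+a(\overline{f'}),\qquad \mathsf J(f\oplus f')=\overline{f'}\oplus\overline f .
\]
Then $B(\varphi)^*=B(\mathsf J\varphi)$ and $\{B(\varphi)^*,B(\varphi')\}=\la\varphi,\varphi'\ra$. For an operator $A$ on $\fh\oplus\fh$ and an orthonormal basis $(u_i)$, put
\[
\widehat A=\tfrac12\sum_iB(Au_i)B(u_i)^*,\qquad A^\#=-\mathsf JA^*\mathsf J .
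\]
The difference $\widehat{A^\#}-\widehat A$ is a constant, and $[\widehat A,B(\varphi)]=B(A\varphi)$ if $A=A^\#$. Let $\mathfrak p=\{A:A=A^*=A^\#\}$. For $A\in\mathfrak p$ we have $\|\widehat A\|=\frac14\Tr|A|$.

\step1 We choose the transformation. The function
\[
\psi(n)=n-\frac12+\frac1L\log\frac{n+\epsilon}{1-n+\epsilon}
\]
is an increasing bijection from $(-\epsilon,1+\epsilon)$ onto $\R$. Let $f$ be an even function with $f'=\psi^{-1}-\frac12$, and let $\Psi_0$ be an eigenvector for $E$. Since $f'(\pm\infty)=\pm(\frac12+\epsilon)$, the function
\[
\mathfrak p\ni\Theta\mapsto\log\la\Psi_0,e^{\widehat\Theta}\Psi_0\ra-\tfrac12\Tr f(\Theta)
\]
tends to $-\infty$ at infinity. Let $\Theta$ be a maximizer, and set
\[
G=e^{\Theta/2},\qquad\cG=e^{\widehat\Theta/2},\qquad\Psi=\cG\Psi_0/\|\cG\Psi_0\|.
\]
Then $\cG B(\varphi)\cG^{-1}=B(G\varphi)$. We write $\la\cdot\ra$ for expectations in $\Psi$ and define $\Gamma=\big(\begin{smallmatrix}\gamma&\alpha\\ \alpha^*&1-\bar\gamma\end{smallmatrix}\big)$ by $\la\varphi',\Gamma\varphi\ra=\la B(\varphi)B(\varphi')^*\ra$.

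For $A\in\mathfrak p$, define $\Theta_s\in\mathfrak p$ by $e^{\Theta_s}=Ge^{sA}G$. Then $e^{\widehat\Theta_s}=\cG e^{s\widehat A}\cG$, because both sides are positive, have determinant one, and induce the same automorphism of the fields. By maximality,
\begin{equation}\label{max}
\log\la e^{s\widehat A}\ra\le\tfrac12\Tr f(\Theta_s)-\tfrac12\Tr f(\Theta),
\end{equation}
with equality at $s=0$. The first derivatives give $\Gamma-\frac12=f'(\Theta)$, that is, $\Theta=\psi(\Gamma)$. Hence {\em $G$ commutes with $\Gamma$, and $\|G^{\pm1}\|\le e$}.

Use an eigenbasis of $\Gamma$, with eigenvalues $n_i$, and put $\theta_i=\psi(n_i)$. If the $\theta_i$ are distinct, the eigenvalues of $\Theta_s$ are
\[
\theta_i+sA_{ii}+\frac{s^2}2\sum_{j\ne i}|A_{ij}|^2\coth\frac{\theta_i-\theta_j}2+O(s^3).
\]
Therefore
\[
\frac{d^2}{ds^2}\Tr f(\Theta_s)\Big|_{s=0}=\sum_{i,j}|A_{ij}|^2\,\frac{n_i-n_j}2\coth\frac{\theta_i-\theta_j}2,
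\]
where the weight means $1/\psi'(n_i)$ if $n_i=n_j$. This formula extends to degenerate spectra by continuity. Let $\pi_{ij}=n_i(1-n_j)+n_j(1-n_i)$. The weight is at most $\frac12|n_i-n_j|+1/\psi'(n)$ for some $n$ between $n_i$ and $n_j$, and hence at most $\frac32\min\{1,L(\pi_{ij}+\epsilon)\}$. The second derivatives in \eqref{max} now give
\begin{equation}\label{var}
\|(\widehat A-\la\widehat A\ra)\Psi\|^2\le C\|A\|_\Gamma^2,\qquad\|A\|_\Gamma^2:=\sum_{i,j}|A_{ij}|^2\min\{1,L(\pi_{ij}+\epsilon)\}.
\end{equation}
The norm $\|\cdot\|_\Gamma$ is invariant under $A\mapsto A^*$ and $A\mapsto A^\#$, so \eqref{var} extends to every $A$. Multiplication by $G^{\pm1}$ on either side changes this norm by a bounded factor. Also $\|1_\fh a1_\fh\oplus0\|_\Gamma\le[a]$, since
\[
\sum|A_{ij}|^2\pi_{ij}=\Tr A^*\Gamma A(1-\Gamma)+\Tr A\Gamma A^*(1-\Gamma).
\]

\step2 We prove \eqref{id} and (a). Put $\la Y\ra_\sim=\la\cG Y\cG^{-1}\ra$. Since $\mathsf JG\mathsf J=G^{-1}$ and $[G,\Gamma]=0$, the functionals $\la\cdot\ra_\sim$ and $\la\cdot\ra$ have the same two-point function. Since $\Psi_0$ is an eigenvector, $\la\cdot\ra_\sim$ gives the value $E$ to the second-quantized Hamiltonian and the value $N$ to the number operator. In particular $\Tr\gamma=N$.

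With $B_i=B(\varphi_i)$, the cumulant
\begin{align*}
\Lambda(\varphi_1,\dots,\varphi_4)={}&\la B_1B_2B_3B_4\ra-\la B_1B_2\ra\la B_3B_4\ra\\
&+\la B_1B_3\ra\la B_2B_4\ra-\la B_1B_4\ra\la B_2B_3\ra
\end{align*}
is totally antisymmetric. The cumulant of $\la\cdot\ra_\sim$ is $\Lambda(G\varphi_1,\dots,G\varphi_4)$. For $f_i\in\fh$, define $\cC(|f_1\otimes f_2\ra\la f_3\otimes f_4|)$ as the cumulant of $a^*(f_1)a^*(f_2)a(f_4)a(f_3)$ with respect to $\la\cdot\ra_\sim$. The three pairings produce the direct, exchange and pairing terms, which proves \eqref{id}.

By antisymmetry, $\cC(a\otimes b)$ is the covariance of the second quantizations of $a$ and $b$ with respect to $\la\cdot\ra_\sim$, minus their covariance in the quasi-free state with matrix $\Gamma$. The first is bounded by $C[a][b]$, by \eqref{var} and $\cG\widehat A\cG^{-1}=\widehat{GAG^{-1}}$. So is the second, because the quasi-free variance of $\widehat A$ is at most $C\sum|A_{ij}|^2\pi_{ij}$.

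\step3 We prove (b). Take an orthonormal basis with $\mathsf Ju_q=u_q$, and put $b_q=B(u_q)$. For an antisymmetric $3$-tensor $y$, set
\[
Y=\sum y_{qrs}b_qb_rb_s,\qquad Y_q=\{b_q,Y\}=3\sum_{r,s}y_{qrs}b_rb_s,\qquad R=Y-\sum_q\la Y_q\ra b_q .
\]
Then $\Lambda(\varphi,y)=\la B(\varphi)R\ra=-\la RB(\varphi)\ra$.

We have $\{Y^*,Y\}\le\frac12\sum_q\{Y_q^*,Y_q\}$. Indeed, expand both sides in pairs of cubic monomials. Pairs with no or two common indices contribute zero to both sides, and pairs with one common index contribute equally. A monomial paired with itself contributes $\frac14$ on the left and $\frac34$ on the right. Adding the terms linear in $b_q$ and using \eqref{var}, we obtain
\[
\la\{R^*,R\}\ra\le\tfrac12\sum_q\big\la\{(Y_q-\la Y_q\ra)^*,Y_q-\la Y_q\ra\}\big\ra\le C\|y\|^2 .
\]
It follows, for every $3$-tensor $y$, that
\[
|\Lambda(G\varphi,y)|^2\le C\|y\|^2\min\{\la\varphi,\Gamma\varphi\ra,\la\varphi,(1-\Gamma)\varphi\ra\}.
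\]
Expand the leg of $V$ that carries $Q$ in an orthonormal basis of the range of $Q$. Then (b) follows from the Cauchy--Schwarz inequality.

\step4 We prove (c). Let $c_\pm(f)=\cG^{\pm1}a(f)\cG^{\mp1}=B(G^{\mp1}(f\oplus0))^*$. For a fixed sign these operators anticommute, and
\[
\|c_\pm(f)\|\le C\|f\|,\qquad\|c_\pm(f)\Psi\|^2\le C\la f,\gamma f\ra .
\]
Extend $c_\pm(f\otimes f')=c_\pm(f')c_\pm(f)$ to $\fh\otimes\fh$, and define
\[
\cD(|u\ra\la u|)=\|c_+(u)\Psi\|^2+\|c_-(u)\Psi\|^2+2\la u,(\gamma\otimes\gamma)u\ra .
\]
The number $\cC(|u\ra\la u|)$ is the covariance of $c_-(u)^*$ and $c_+(u)$ in $\Psi$, minus the direct and exchange pairings. Thus $|\cC(|u\ra\la u|)|\le\cD(|u\ra\la u|)$. The first bound on $\cD$ follows by diagonalizing $a$ and $b$.

For the second, write $1_\fh a1_\fh=\sum a_i|f_i\ra\la f_i|$, $c_i=c_\pm(f_i)$ and $M=\sum a_ic_i^*c_i$. The matrix $\{c_i,c_j^*\}$ is nonnegative, so $\sum a_ia_jc_i^*c_j^*c_jc_i\le M^2$. Finally, $\la M\ra\le C\Tr a\gamma$, and the variance of $M$ is at most $C[a]^2$ by \eqref{var}.
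\end{proof}

If $\|A\|,\|A'\|\le1$ and $B=B_r(z)$, part (c) gives
\begin{equation}\label{Dball}
\int\cD\big(A1_BA^*\otimes A'1_BA'^*\big)\,dz\le Cr^6\|\rho_{A^*A}\|_\infty\Tr A'^*\gamma A' .
\end{equation}
The next lemma controls the singularity of $w$.

\begin{lem}\label{lem:LO}
Let $\|A\|\le1$ and $\sigma=A^*\gamma_+A$. Then
\[
\cD\big((A\otimes A)w(A\otimes A)^*\big)\le CD(\rho_\sigma)+CL\Tr|p|\sigma .
\]
\end{lem}

\begin{proof}
Let $U_k=u(p/k)$, where $0\le u\le1$ is smooth, vanishes on $B_1(0)$ and equals one outside $B_2(0)$. In \eqref{FL}, insert on both sides of $1_B\otimes1_B$ the identity
\[
1=U_{1/r}\otimes U_{1/r}+\sum_{j\ge0}\big((U_{k/2}-U_k)\otimes U_{k/2}+U_k\otimes(U_{k/2}-U_k)\big),
\]
where $k=2^{-j}/r$. Since $\cD$ is positive, the triangle inequality bounds the square root of the left side of the lemma by the sum of the square roots of the diagonal terms. By \eqref{Dball}, the $j$-th term is at most
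\[
C2^{-3j}\int_0^\infty\Tr1(|p|>2^{-j-1}/r)\sigma\,\frac{dr}{r^2}=C2^{-2j}\Tr|p|\sigma .
\]
For the remaining term, use (c) with $a=AU_{1/r}1_BU_{1/r}A^*$, for which $a^2\le a$. The part containing $L$ integrates to at most $CL\Tr|p|\sigma$. The operator $1-U_{1/r}$ is the convolution with a function $\varphi_r$ whose $L^1$ norm does not depend on $r$. Hence the density of $U_{1/r}\sigma U_{1/r}$ is at most $2\rho_\sigma+C|\varphi_r|*\rho_\sigma$. By Young's inequality, $\int(\Tr a\gamma)^2dz\le C\int(\int_B\rho_\sigma)^2dz$, and this integrates to $CD(\rho_\sigma)$.
\end{proof}

\section{Reduction to finite dimensions}\label{sec3}

To use Proposition \ref{prop:G}, we need a space $\fh$ that is small compared with $1/\epsilon$. We call $\fh$ {\em admissible} if, for some $L\le C(\log N)^2$,
\[
\dim\fh\le e^{L/4}\quad\text{and}\quad\la f,|p|f\ra\le e^{L/4}\la f',|p|f'\ra\ \text{ for all unit vectors }f,f'\in\fh .
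\]
This property is invariant under dilations, and we may assume $L\ge(\log N)^2$.

\begin{lem}\label{lem:fin}
Let $m\in\{0,1\}$, $\kappa\le2\kappa_N$ and $A=\sum_j(p_j^2+m^2)^{1/2}+N^2$. Let $\cS\subset\R^{3N}$ be a symmetric set. Suppose that $\kappa W\le\vartheta A$, with a fixed $\vartheta<1$, on the antisymmetric functions with Fourier support in $\cS$. Suppose also that the infimum $E_\cS$ of $H_N$ over these functions is negative. Then there is an admissible $\fh$ whose lowest eigenvalue satisfies $E\le E_\cS+\frac1{2N}$.
\end{lem}

\begin{proof}
On the subspace defined by $\cS$, let $Y$ be the compression of $A^{-1/2}\kappa WA^{-1/2}$. Then $\|Y\|\le\vartheta$, and Hardy's inequality gives $\|A^{1/2}YA^{-1/2}\|\le N^2$. By interpolation, $\|A^sYA^{-s}\|\le(1+\vartheta)/2$ for $s=c/\log N$.

The compression of $H_N+N^2+mN$ is $A^{1/2}(1-Y)A^{1/2}$. Take a unit vector $\Psi$ in the spectral subspace of the compressed $H_N$ for $[E_\cS,E_\cS+\frac1{8N}]$. A Neumann series gives $\|A^{1/2+s}\Psi\|\le CN^2$. Cutting off at $A\le k_1:=N^{6/s}$ and normalizing, we get $\Psi_1$ with energy at most $E_\cS+\frac1{4N}$ and $\|\nabla\Psi_1\|\le k_1$.

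Next we localize in space. Let $\zeta$ be a normalized smooth bump function at scale $R=N^3$, and put
\[
\chi_{\mathbf z}(x_1,\dots,x_N)^2=\frac1{N!}\sum_{\pi\in S_N}\prod_j\zeta(x_j-z_{\pi(j)})^2,\qquad\mathbf z\in\R^{3N}.
\]
Then $\int\chi_{\mathbf z}^2\,d\mathbf z=1$. If one coordinate is moved by $y$, the change of $\chi_{\mathbf z}$ has norm at most $C\min\{1,|y|/R\}$ in $L^2(d\mathbf z)$. The jump kernel of $\sqrt{p^2+m^2}$ is bounded by $C|y|^{-4}$. So, with $\eta=(Nk_1)^{-2}$, the IMS localization error for $H_N+\eta\sum p_j^2$ is $O(N/R)$.

For some $\mathbf z$ we obtain a unit vector $\Psi_2\in\bigwedge^NH_0^1(\Omega)$, where $|\Omega|\le CNR^3$, in which this operator has expectation at most $E_\cS+\frac1{3N}$. Since $\pm H_N\le CT$, it follows that $\|\nabla\Psi_2\|\le C\sqrt N/\eta$.

Let $\fh$ be spanned by the Dirichlet eigenfunctions of $\Omega$ with eigenvalue at most $k_2^2$. The part of $\Psi_2$ orthogonal to $\bigwedge^N\fh$ has squared $H^{1/2}$ norm at most $C\|\nabla\Psi_2\|^2/k_2$. If $k_2$ is a large fixed power of $k_1$, removing this part changes the energy by $o(1/N)$. Finally, $\dim\fh\le C|\Omega|k_2^3$ by the Berezin--Li--Yau bound, and $c|\Omega|^{-1/3}\le\la f,|p|f\ra\le k_2$ for unit vectors $f\in\fh$. Since $\log k_2\le C(\log N)^2$, the space $\fh$ is admissible.
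\end{proof}

In the critical case we obtain $\cS$ by breaking the dilation invariance.

\begin{lem}\label{lem:scale}
Let $m=0$ and $\kappa=(1+C_1N^{-5/3})\kappa_N$, with $C_1$ a large constant. Then there is an admissible $\fh$ with $E<0$.
\end{lem}

\begin{proof}
Let $n=\lceil\delta N\rceil$ with a small fixed $\delta$. Let $\beta$ be the mean of the $n$ largest numbers among $\log|p_1|,\dots,\log|p_N|$. It is $n^{-1}$-Lipschitz in each $\log|p_j|$. Choose a real $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta^2=1$, and put $\Psi_s=\zeta(\beta-s)\Psi$.

Integration over $s$ reproduces $\la\Psi,T\Psi\ra$ exactly. It reproduces $\la\Psi,W\Psi\ra$ up to
\[
\frac C{n^2}\sum_{i\ne j}\iint\frac{\log^2(|p_i+q|/|p_i|)}{|q|^2}\,|\widehat\Psi(\mathbf p)|\,|\widehat\Psi(\dots,p_i+q,\dots,p_j-q,\dots)|\,dq\,d\mathbf p .
\]
We apply the Schur test with
\[
\int\frac{\log^2(|p|/|p'|)}{|p-p'|^2}\frac{|p|^2}{|p'|^2}\,dp'=C|p|,
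\]
and bound the error by $CNn^{-2}\la\Psi,T\Psi\ra$. Take $\Psi$ almost optimal for $\kappa_N$. If $C_1$ is large, then for some $s$ with $\Psi_s\ne0$,
\[
\la\Psi_s,H_N\Psi_s\ra\le-N^{-5/3}\la\Psi_s,T\Psi_s\ra .
\]
After a dilation, $s=0$. On $\cS=\{|\beta|\le1\}$ we have $T\ge n/e$, so $E_\cS\le-1/N$.

On $\cS$, fewer than $n$ particles lie in the range of $U=1(|p|>e)$. Kato's inequality gives $w\le2(U\otimes U)w(U\otimes U)+C$. The interaction among $n'<n$ such particles is at most $T/\kappa_{n'}\le Cn^{2/3}T$. Hence
\[
\kappa W\le C\delta^{2/3}T+CN^{4/3}\le\tfrac12(T+N^2)
\]
on this subspace, and Lemma \ref{lem:fin} applies.
\end{proof}

\section{From HFB pairs to Slater determinants}\label{sec4}

In this section and the next we use semiclassical units. We assume $0\le m\le m_0$ and $c_0h^3\le g\le h^3/c_0$, and set
\[
t=\sqrt{h^2p^2+m^2}-m,\qquad\cE(\gamma,\alpha)=\Tr t\gamma-\frac g2\big(D(\rho_\gamma)-X(\gamma)+X(\alpha)\big).
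\]
We write $\cE(\gamma)=\cE(\gamma,0)$. The errors are measured by
\[
(\ell,\fe)=\begin{cases}\big(1,\ h(\log N)^3\big)&\text{if }m=0,\\ \big((\log N)^2,\ h^{1/3}(\log N)^3\big)&\text{if }m>0.\end{cases}
\]

\subsection{Spectral estimates}
Let $H_0=t-V$, where for some $b_0\ge1$
\begin{equation}\label{hyp}
\|V\|_\infty+\|\nabla V\|_\infty\le b_0,\qquad V\le-1/b_0\ \text{ outside a set $\Omega$ with }|\Omega|\le b_0 .
\end{equation}
The heat kernel of $t$ is positive. The Trotter formula therefore gives, with a universal constant,
\begin{equation}\label{heat}
\rho_{1(H_0\le2b)}\le e^2\,e^{-H_0/b}(x,x)\le Cb^3N\qquad\text{if }b\ge\sup V_++m_0+1 .
\end{equation}
Also $H_0\ge b_0^{-1}-C1_\Omega$. Consequently
\begin{equation}\label{vol}
\begin{gathered}
\|u\|^2\le C\int_\Omega|u|^2+C\|H_0u\|^2,\\
\Tr Q\le C\|\rho_Q\|_\infty\quad\text{for projections }Q\le1\big(H_0\le\tfrac1{2b_0}\big).
\end{gathered}
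\end{equation}

\begin{lem}\label{lem:Weyl}
Let $\Pi_\omega=1(|H_0|\le\omega)$ with $h\le\omega\le1$. Then $\rho_{\Pi_\omega}\le C\ell\omega h^{-3}$. Moreover, if $A=\Pi_{2h}A\Pi_{2h}$ and $\|A\|\le1$, then $gX(A)\le C\fe$.
\end{lem}

\begin{proof}
\step1 Let $\widehat v$ be supported in $\{|hp/s-\xi|\le\delta\}$, where $\frac12\le|\xi|\le2$ and $\delta$ is small. Rotate so that $\xi$ points along the first axis. We claim that
\begin{equation}\label{flux}
\sup_a\int|v(a,x_\perp)|^2dx_\perp\le C\,\frac{s+m}{sh}\,\|H_0v\|\,\|v\| .
\end{equation}
Since $V$ is real, and with $p=(p_1,p_\perp)$, $p'=(p_1',p_\perp)$,
\[
\frac2h\operatorname{Im}\la1_{x_1>a}v,H_0v\ra=\frac1{2\pi}\iiint\Upsilon\,e^{ia(p_1-p_1')}\,\widehat v(p)\overline{\widehat v(p')}\,dp_1\,dp_1'\,dp_\perp,
\]
where
\[
\Upsilon=\frac{h(p_1+p_1')}{\sqrt{h^2p^2+m^2}+\sqrt{h^2p'^2+m^2}} .
\]
On the support, $\Upsilon=\upsilon(1+\varrho)$ with a constant $\upsilon\asymp s/(s+m)$. After rescaling the support to unit size, $\varrho$ and all its derivatives are $O(\delta)$. The term $\upsilon$ gives $\upsilon\int|v(a,x_\perp)|^2dx_\perp$. Multiply $\varrho$ by a cutoff and expand it as a Fourier integral in $(p_1,p_1')$. The coefficients are multipliers in $p_\perp$ whose suprema have integral $O(\delta)$, and the exponentials only shift $a$. So $\varrho$ contributes at most $C\delta\upsilon$ times the left side of \eqref{flux}. The claim follows.

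\step2 Let $s$ run through $s_0,2s_0,4s_0,\dots$, where $s_0=\sqrt h$. Put $\chi_{\le s}=\chi(hp/s)$, with $\chi$ smooth, equal to one on $B_1(0)$ and supported in $B_2(0)$. Set $\chi_s=\chi_{\le s}-\chi_{\le s/2}$, with the convention $\chi_{\le s_0/2}=0$.

Let $u$ be a unit vector in the range of $\Pi_\omega$. The identity $tu=H_0u+Vu$, used twice, gives $\|h^2p^2u\|\le C$. For $s>s_0$, the function $\chi_su$ is a sum of boundedly many pieces $v$ as in Step 1. The corresponding multipliers have commutators with $V$ of norm at most $Ch/s$. Hence
\[
\|v\|\le C\min\{1,s^{-2}\},\qquad\|H_0v\|\le C\omega/s .
\]
By \eqref{flux} and Bernstein's inequality in $x_\perp$,
\begin{equation}\label{pt}
\begin{aligned}
|\chi_su(x)|^2&\le C(s+m)\min\{1,s^{-2}\}\,\omega h^{-3},\\
\int_{B_r(y)}|\chi_su|^2&\le Cr\,\frac{(s+m)\,\omega}{s^2h}\min\{1,s^{-2}\}.
\end{aligned}
\end{equation}
For $s=s_0$, both bounds follow from Bernstein's inequality alone. Since $\rho_{\Pi_\omega}(x)=\sup_u|u(x)|^2$, summation over $s$ proves the first assertion.

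\step3 Let $\omega=2h$. We have $|A(x,y)|^2\le\rho_{\Pi_\omega}(x)\rho_{\Pi_\omega}(y)$ and $\|A\|_2^2\le C\ell h^{-2}$. Splitting the integral at $|x-y|=(\ell h^{-2})^{-1/3}$ gives $X(A)\le C(\ell h^{-2})^{4/3}$. This suffices if $m>0$.

If $m=0$, then \eqref{pt} gives $\int_{B_r(y)}|\chi_su|^2\le Cs^{-1}\min\{r^3h^{-2},r,1\}$. Hence
\[
\int\frac{|\chi_su(x)|^2}{|x-y|}\,dx\le\frac Cs\log N .
\]
Apply \eqref{vol} to $\chi_{\le s}u_i$, with $(u_i)$ an orthonormal basis of the range of $\Pi_\omega$. For $s\le1$ this gives
\[
\|\chi_{\le s}\Pi_\omega\|_2^2\le Csh^{-2}+Ch^{-2}(h/s)^2\le Csh^{-2}.
\]
The columns of $A\chi_{\le s}$ lie in the range of $\Pi_\omega$, so for all $s$
\[
X(\chi_sA\chi_{\le s})\le Cs^{-1}(\log N)\|A\chi_{\le s}\|_2^2\le C\min\{1,s^{-1}\}h^{-2}\log N .
\]
The same holds for $\chi_{\le s/2}A\chi_s$. These operators sum to $A$, and $X^{1/2}$ is a norm. Therefore $X(A)\le Ch^{-2}(\log N)^3$.
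\end{proof}

Let $J\asymp\log N$ be the largest integer with $2^Jh\le1/(2b_0)$, and let $\omega_j=2^{|j|}h$. We decompose the identity into the blocks
\begin{gather*}
Q_0=\Pi_h,\qquad Q_{\pm j}=1(\omega_{j-1}<\pm H_0\le\omega_j)\quad(1\le j\le J),\\
Q_{\pm(J+1)}=1(\pm H_0>\omega_J).
\end{gather*}
By \eqref{heat}, \eqref{vol} and Lemma \ref{lem:Weyl},
\begin{equation}\label{blocks}
\Tr Q_j+\|\rho_{Q_j}\|_\infty\le C\min\{\ell\omega_j,1\}\,h^{-3}\qquad\text{for }j\ne J+1 .
\end{equation}
If $Q,Q'$ are spectral projections of $H_0$ on sets at distance $d$, then testing on eigenvectors gives
\begin{equation}\label{sep}
\|QaQ'\|_2\le d^{-1}\|[H_0,a]\|\min\{\Tr Q,\Tr Q'\}^{1/2}.
\end{equation}

\subsection{A coercivity estimate}
Given $\gamma$, we measure its excitations outside the window $Q_0$ by
\[
\cT=\Tr H_01(H_0>h)\gamma+\Tr|H_0|1(H_0<-h)(1-\gamma).
\]

\begin{prop}\label{prop:HF}
Let $(\gamma,\alpha)$ be an HFB pair with $\Tr\gamma=\Tr h|p|\gamma=N$ and $D(\rho_\gamma)\ge c_0N^2$. Then there are a potential $V$ satisfying \eqref{hyp} and projections $P\in\cP_N$, $P'\in\cP_{N+1}$ such that
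\begin{equation}\label{coer}
\cE(P)+\tfrac12\cT\le\cE(\gamma,\alpha)+C\fe,\qquad\cE(P')\le\cE(\gamma,\alpha)-c .
\end{equation}
Moreover, $\Tr h|p|P\ge cN$, $\Tr h|p|P'\le CN$, $\cT\le CN$, and
\[
\|g\rho_\gamma*|x|^{-1}\|_\infty\le C+Ch^2\cT .
\]
All constants, including $b_0$, depend only on $c_0$ and $m_0$.
\end{prop}

\begin{proof}
\step1 We construct $V$. Write $\rho=\rho_\gamma$. For a large $M$, put
\[
\rho_M=\min\{\rho,MN\},\qquad\phi=g\rho_M*|x|^{-1}.
\]
In this step the constants are independent of $M$, unless indicated. By \eqref{DH}, $\rho/N$ is bounded in $L^1\cap L^{4/3}$. Hence
\[
\|\phi\|_4\le C,\quad\|\phi\|_\infty\le CM^{1/9},\quad\|\nabla\phi\|_\infty\le C_M,\quad\|\rho-\rho_M\|_1\le CM^{-1/3}N .
\]
The second bound comes from splitting the convolution at distance $M^{-4/9}$.

For $r<R$ we have
\[
D(\rho/N)\le Cr^{1/2}+\frac1{rN}\sup_y\int_{B_R(y)}\rho+\frac1R .
\]
So, after a translation,
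\begin{equation}\label{ball}
\int_{B_R(0)}\rho_M\ge cN
\end{equation}
for a fixed $R$, and $\phi\ge c/(1+|x|)$.

Consider the disjoint balls of radius $4^j$ centered at $(2\cdot4^j,0,0)$, $1\le j\le j_0$. On the $j$-th ball, $\phi\ge c_14^{-j}$. By Weyl's law, this ball carries at least $cN$ Dirichlet eigenfunctions with $h\sqrt{-\Delta_D}\le\frac12c_14^{-j}$. On the union of the balls, $t\le h|p|\le h\sqrt{-\Delta_D}$ as forms, because $(-\Delta+s)^{-1}\ge(-\Delta_D+s)^{-1}$ for $s>0$. With a large fixed $j_0$, we conclude that $t-\phi$ has at least $2N$ eigenvalues below some $-\mu_0<0$, independent of $M$ and $N$.

Let $-\mu$ be the $N$-th eigenvalue, and put $V=\phi-\mu$. Then \eqref{hyp} holds with $b_0$ depending on $M$. Also $\cT\le\Tr H_0\gamma+\Tr(H_0)_-\le C_MN$.

Let $b=\|\phi\|_\infty+m_0+1$ and $F_1=1(H_0>2b)$. Then $\Tr h|p|F_1\gamma F_1\le2\cT$. By \eqref{heat}, $\rho\le2\rho_{F_1\gamma F_1}+CM^{1/3}N$. For large $M$ it follows that $\rho-\rho_M\le2\rho_{F_1\gamma F_1}$. Kato's inequality now gives the bound on $g\rho*|x|^{-1}$, and \eqref{DH} gives
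\begin{equation}\label{trunc}
gD(\rho-\rho_M)\le CM^{-2/9}\cT\le\tfrac14\cT .
\end{equation}
We fix $M$ so that the last inequality holds.

\step2 Define
\[
\cF(\sigma)=\Tr(t-\phi)\sigma+\frac g2D(\rho_M)+\frac g2X(\sigma)=\cE(\sigma)+\frac g2D(\rho_\sigma-\rho_M)\ge\cE(\sigma).
\]
Let $P_0$ project onto $N$ lowest eigenvectors of $H_0$, and let $K=gK_{P_0}$. By \eqref{Kb} and \eqref{heat}, $0\le K\le Ch^2$. Splitting the kernel at $|x-y|=h$ gives $\|K\|_2^2\le Ch$. With \eqref{blocks}, we get $\|Q_jK\|_2^2\le C\ell h\omega_j$ for all $j$.

Let $P$ project onto $N$ lowest eigenvectors of $H_1=H_0+Q_0KQ_0$. The $N$-th eigenvalue of $H_1$ lies in $[0,Ch^2]$, and $H_1$ agrees with $H_0$ outside the window. Therefore
\[
P-P_0=Q_0(P-P_0)Q_0,\qquad\Tr H_1(\gamma-P)\ge(1-Ch)\cT .
\]
Expanding $X$ around $P_0$, we have
\begin{align*}
\cF(\gamma)-\cF(P)={}&\Tr H_1(\gamma-P)+\Tr(K-Q_0KQ_0)(\gamma-P_0)\\
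&+\frac g2X(\gamma-P_0)-\frac g2X(P-P_0).
\end{align*}
The last term is $O(\fe)$ by Lemma \ref{lem:Weyl}. Since $\sum_{j\ne0}\omega_j\|Q_j(\gamma-P_0)\|_2^2\le2\cT$, the second term is bounded in absolute value by
\[
2\sum_{j\ne0}\|Q_jK\|_2\|Q_j(\gamma-P_0)\|_2\le C\sqrt{\ell hJ\cT}\le\tfrac18\cT+C\fe .
\]

For the pairing term we use $\alpha\alpha^*\le\gamma(1-\gamma)$, and $h|p|\le Ch^{-1}|H_0|$ on the range of $Q_0^\perp$. Kato's inequality gives $gX(Q_0^\perp\alpha)\le Ch\cT$. Since $Q_0$ is real and $\alpha^T=-\alpha$, the same bound holds for $Q_0\alpha Q_0^\perp$. Lemma \ref{lem:Weyl} gives $gX(Q_0\alpha Q_0)\le C\fe$. Together with \eqref{trunc}, these estimates yield
\[
\cE(\gamma,\alpha)=\cF(\gamma)-\frac g2D(\rho-\rho_M)-\frac g2X(\alpha)\ge\cF(P)+\frac12\cT-C\fe .
\]
This proves the first part of \eqref{coer}. Since $P\le1(H_0\le h)$,
\[
(\mu_0-h)N\le\Tr\phi P\le C\|\rho_P\|_{4/3}.
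\]
By \eqref{DH}, $\Tr h|p|P\ge cN$.

\step3 Choose a unit vector $u$ with $Pu=0$ in the range of $1(t-\phi\le-\mu_0)$, and put $P'=P+|u\ra\la u|$. Then $P'\le1-F_1$, so $\Tr h|p|P'\le CN$ and $gK_{P'}\le Ch^2$. Hence
\[
\cE(P')\le\cF(P')\le\cF(P)-\mu_0+Ch^2 .
\]
This proves the second part of \eqref{coer}, since $\fe\to0$.
\end{proof}

\section{The correlation energy}\label{sec5}

We now show that the coercive term in \eqref{coer} absorbs the cumulant.

\begin{prop}\label{prop:C}
Let $(\gamma,\alpha)$ and $\cC$ be given by Proposition \ref{prop:G}, with $L\le C(\log N)^2$ and $\epsilon\Tr(1+h|p|)1_\fh\le h$. If $(\gamma,\alpha)$ satisfies the assumptions of Proposition \ref{prop:HF}, then
\[
g|\cC(w)|\le\cT+C\fe .
\]
\end{prop}

\begin{proof}
Put $\cT'=\cT+h$, and $\cN_{\pm j}=\Tr Q_{\pm j}\gamma_\pm$ for $j\ge1$. Let $\tau_n=\omega_n(\cN_n+\cN_{-n})$, so that $\sum_n\tau_n\le C\cT'$. Set
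\[
F=Q_J+Q_{J+1},\qquad\Pi=1-F,\qquad Z=1-\Pi\otimes\Pi .
\]
The projection $\Pi$ has rank and density at most $CN$, and
\begin{equation}\label{far}
\Tr(1+h|p|)F\gamma_+F\le C\cT'\le CN .
\end{equation}
Split $w=w_<+w_>$ according to whether $r<r_1$ or $r>r_1$ in \eqref{FL}. We bound the contributions of $w-ZwZ$, $Zw_<Z$ and $Zw_>Z$, each by $\frac14\cT'+C\fe$.

\step1 The operator $w-ZwZ$ is the sum of
\[
w_{iji'j'}=(Q_i\otimes Q_{i'})\,w\,(Q_j\otimes Q_{j'})
\]
over all indices with $i,i'\le J-1$ or $j,j'\le J-1$. We call $(i,j)$ and $(i',j')$ the vertices. Each vertex has an index at most $J-1$. Let
\[
n=\max\{|i|,|j|,|i'|,|j'|\},\qquad\omega_{ij}=\min\{\omega_i,\omega_j\}.
\]

The terms with $n\le1$ add up to the compression of $w$ by $\Pi_{2h}\otimes\Pi_{2h}$. By \eqref{FL}, Proposition \ref{prop:G}(a) and Lemma \ref{lem:Weyl}, they contribute at most
\[
Cg\int\|\Pi_{2h}e_k\Pi_{2h}\|_2^2\,\frac{dk}{|k|^2}=CgX(\Pi_{2h})\le C\fe .
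\]
For $n\ge2$ there are two cases.

{\em Case 1: some vertex, say $(i,j)$, contains an index $\pm n$ and has $|i-j|\ge2$.} The corresponding spectral sets are at distance at least $\omega_n/4$, and $\|[H_0,e_k]\|\le h|k|$. By \eqref{blocks} and \eqref{sep},
\[
\|Q_ie_kQ_j\|_2^2\le C\ell\omega_{ij}h^{-3}\min\{1,h|k|/\omega_n\}^2 .
\]
At the other vertex, drop one projection and keep one whose density is at most $C\ell\omega_{i'j'}h^{-3}$. Plancherel's theorem in $y$ gives
\begin{align*}
\|w_{iji'j'}\|_2^2&\le C\ell\omega_{i'j'}h^{-3}\int\big\|Q_i|\cdot-y|^{-1}Q_j\big\|_2^2\,dy\\
&=C\ell\omega_{i'j'}h^{-3}\int\|Q_ie_kQ_j\|_2^2\,\frac{dk}{|k|^4}\le C\ell^2\,\frac{\omega_{ij}\omega_{i'j'}}{h^5\omega_n}.
\end{align*}
Proposition \ref{prop:G}(b), applied to the index $\pm n$, yields
\[
g|\cC(w_{iji'j'})|\le C\ell\sqrt{h\tau_n}\,\frac{\sqrt{\omega_{ij}\omega_{i'j'}}}{\omega_n}.
\]

{\em Case 2: otherwise.} We may assume that $(i,j)$ contains an index $\pm n$ and that $|i-j|\le1$. Then $i,j$ are nonzero and have the same sign. None of the four indices equals $J+1$, since such an index would put us in Case 1. By \eqref{Kb} and \eqref{blocks}, the exchange operators of all four blocks have norm at most $C/h$. Hence
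\[
\int[Q_ie_kQ_j]^2\frac{dk}{|k|^2}\le\frac{CL}h(\cN_i+\cN_j),\qquad\int\|Q_{i'}e_kQ_{j'}\|_2^2\frac{dk}{|k|^2}\le\frac{C\ell\omega_{i'j'}}{h^4}.
\]
Proposition \ref{prop:G}(a) yields
\[
g|\cC(w_{iji'j'})|\le C\sqrt{\ell Lh(\tau_n+\tau_{n-1})}\,\sqrt{\omega_{i'j'}/\omega_n}.
\]

We have $\sum_{|i|,|j|\le n}(\omega_{ij}/\omega_n)^{1/2}\le C$, and in Case 2 there are boundedly many pairs $(i,j)$ for each $n$. The two cases together therefore contribute at most
\[
C\ell\sqrt{Lh}\sum_{n\le J+1}\sqrt{\tau_n}\le\tfrac14\cT'+C\ell^2LJh\le\tfrac14\cT'+C\fe .
\]

\step2 By Proposition \ref{prop:G}(c), $|\cC(Zw_<Z)|\le\cD(Zw_<Z)$. Let $U=1(h|p|>M_1)$ with $M_1\ge1$, and write
\[
Z=F\otimes\Pi+\Pi\otimes F+FU^\perp\otimes F+FU\otimes FU^\perp+FU\otimes FU .
\]
Then $Zw_<Z\le5\sum Yw_<Y^*$, where $Y$ runs through these five terms. By \eqref{Dball} and \eqref{far}, the first four contribute at most $Cr_1^2M_1^3\cT'$ to $g\cD(Zw_<Z)$.

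For the last, use $w_<\le w$ and Lemma \ref{lem:LO} with $\sigma=UF\gamma_+FU$. By \eqref{far}, $\Tr h|p|\sigma\le C\cT'$ and $\Tr\sigma\le CN/M_1$. So \eqref{DH} bounds this contribution by $C(M_1^{-2/3}+Lh^2)\cT'$. We fix first $M_1$ large and then $r_1$ small, so that the total is at most $\frac14\cT'$.

\step3 We have $0\le\widehat{w_>}(k)\le C\min\{|k|^{-2},|k|^{-4}\}$, with $C$ depending on $r_1$. Expand $Z(e_k\otimes e_{-k})Z$ using $Z=F\otimes F+F\otimes\Pi+\Pi\otimes F$. In each term, either one factor is $Fe_{\pm k}F$, or the two factors are $Fe_{\pm k}\Pi$ and its adjoint. Every factor $a$ satisfies $[a]^2\le CLN$, and $[Fe_kF]^2\le CL\cT'$.

To estimate $Fe_k\Pi$, write $\Pi=Q_{J-1}+\sum_{j\le J-2}Q_j$. The second part is spectrally separated from $F$ by a fixed distance, so \eqref{sep} gives
\[
[Fe_k\Pi]^2\le CL\big(\cT'+N\min\{1,h|k|\}^2\big).
\]
By Proposition \ref{prop:G}(a),
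\[
g|\cC(Zw_>Z)|\le CgL\big(\sqrt{N\cT'}+Nh\big)\le\tfrac14\cT'+C\fe .
\]
This completes the proof.
\end{proof}

We return to the original units and collect the results. Here $\fe=N^{-1/3}(\log N)^3$ if $m=0$, and $\fe=N^{-1/9}(\log N)^3$ if $m=1$.

\begin{prop}\label{prop:main}
Let $m\in\{0,1\}$ and $c_0\le\kappa N^{2/3}\le1/c_0$. Let $E$ be either the lowest eigenvalue for an admissible $\fh$, or the energy of an HFB pair with $\Tr\gamma=N$. If $E<-c_0mN$, then there is $P\in\cP_N$ with
\[
\cE^\HF_{m,\kappa}(P)\le E+C\fe N^{-1}\Tr|p|P .
\]
\end{prop}

\begin{proof}
In the first case apply Proposition \ref{prop:G}, and in the second put $\cC=0$. Let $\lambda=N^{-1}\Tr|p|\gamma$, and dilate so that $\Tr h|p|\gamma=N$. Then
\[
E/\lambda=\cE(\gamma,\alpha)-\frac g2\cC(w),
\]
where $g=h\kappa$ and the mass in $t$ is $m/\lambda$. In the first case, admissibility gives $\epsilon\Tr(1+h|p|)1_\fh\le2e^{-L/2}\le h$.

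Kato's inequality and Lemma \ref{lem:LO} with $A=1$ show that
\[
\Tr t\gamma+|E|/\lambda\le CgD(\rho_\gamma)+o(N)\le CN .
\]
Thus $m/\lambda\le m_0$ for a constant $m_0$. Jensen's inequality then gives $\Tr t\gamma\ge cN$, and hence $D(\rho_\gamma)\ge cN^2$. Propositions \ref{prop:HF} and \ref{prop:C} apply and yield $\cE(P)\le E/\lambda+C\fe$, with $\Tr h|p|P\ge cN$. Undoing the dilation proves the claim.
\end{proof}

\section{Proofs of the main theorems}\label{sec6}

\subsection{Upper bounds in Theorem \ref{thm1}}
Take $m=0$ and $\kappa$ as in Lemma \ref{lem:scale}. By Proposition \ref{prop:main} and the definition of $\kappa_N^\HF$,
\[
\Big(1-\frac\kappa{\kappa_N^\HF}\Big)\Tr|p|P\le\cE^\HF_{0,\kappa}(P)\le CN^{-4/3}(\log N)^3\,\Tr|p|P .
\]
This is the upper bound in \eqref{main1}. For $\kappa$ slightly larger than $\kappa_N^\HFB$ there is an HFB pair with negative energy, and the same argument proves \eqref{main2}.

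\subsection{Lower bounds in Theorem \ref{thm1}}
Let $m=0$ and $g=h\kappa_N^\HF$. By \cite[Theorem 1.4]{CGNO}, there is $\gamma\in\cP_N$ with $\cE(\gamma)=0$ whose range is spanned by eigenfunctions of
\[
H_\gamma=h|p|-g\rho_\gamma*|x|^{-1}+gK_\gamma
\]
with negative eigenvalues. We scale it so that $\Tr h|p|\gamma=N$. Then $gD(\rho_\gamma)\ge2N$, and Proposition \ref{prop:HF} applies. It gives
\[
\big(1-\kappa_N^\HF/\kappa_{N+1}^\HF\big)\Tr h|p|P'\le\cE(P')\le-c,
\]
which proves \eqref{main3}. Since $\cE(P)\ge0$, it also gives $\cT\le C\fe$, and hence $h|p|\le H_\gamma+C$. It remains to prove the lower bound in \eqref{main1}, which we do in three steps.

\step1 We find a one-body observable with large fluctuations. By \eqref{ball}, there is a fixed real $v\in C_c^\infty(\R^3)$ with $\int\rho_\gamma\,\partial_1v\ge cN$. Indeed, take $\partial_1v\ge1$ on $B_R(0)$, with the negative part of $\partial_1v$ uniformly small. Put $z=(1-\gamma)v\gamma$ and $\nu=\|z\|_2$. We claim that
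\begin{equation}\label{nu}
\nu\ge c/h .
\end{equation}

Let $S=e^{i\beta hp_1}$ with a small fixed $\beta>0$, and let $P_-=1(H_0<-h)$. Then
\[
\|\gamma-P_-\|_2^2\le\Tr Q_0+\cT/h\le Ch^{-2}.
\]
Since $\|[H_0,S]\|\le Ch$, \eqref{blocks} and \eqref{sep} give
\[
\|[P_-,S]\|_2^2\le C\Tr Q_0+C\sum_{j<0}(h/\omega_j)^2\Tr Q_j\le Ch^{-2}.
\]
Therefore $|\Tr\gamma[S,v]|\le2\|[\gamma,S]\|_2\,\nu\le C\nu/h$. On the other hand, $[S,v]=\beta h(\partial_1v+O(h))S$ and $\|(S-1)\gamma\|_2^2\le2\beta N$. For small $\beta$ this gives $|\Tr\gamma[S,v]|\ge c\beta hN$, and \eqref{nu} follows.

\step2 We estimate the energy of $z$. The operator $[K_\gamma,v]$ has Hilbert--Schmidt norm at most $C\sqrt N$. Thus $[H_\gamma,z]=(1-\gamma)[H_\gamma,v]\gamma$ has operator norm at most $Ch$. Furthermore,
\[
\Tr z^*[H_\gamma,z]=\tfrac12\Tr\gamma[v,[H_\gamma,v]]\le\tfrac h2\Tr\gamma[v,[|p|,v]],
\]
because the exchange contribution is negative. The last double commutator has kernel $\pi^{-2}(v(x)-v(y))^2|x-y|^{-4}$. Its part with $|x-y|\le h$ has operator norm at most $Ch$, and the rest has Hilbert--Schmidt norm at most $Ch^{-1/2}$. Hence
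\begin{equation}\label{z1}
\Tr z^*[H_\gamma,z]\le C/h\le Ch\nu^2 .
\end{equation}
Using $h|p|\le H_\gamma+C$ and $H_\gamma\gamma\le0$, we also obtain
\begin{equation}\label{z2}
\Tr h|p|(zz^*+z^*z)\le C\nu^2 .
\end{equation}

\step3 Let $\eta=\kappa_N^\HF/\kappa_N-1$, so that
\[
\mathbb H=(1+\eta)hT-gW\ge0 .
\]
We already know that $0\le\eta\le Ch^4(\log N)^3$. The Slater determinant $\Phi$ of $\gamma$ satisfies $\la\Phi,\mathbb H\Phi\ra=\eta N$. Consider $\Xi=(\sum_jz_j)^2\Phi$, which has exactly two particles and two holes relative to $\Phi$. By Wick's theorem,
\[
\la\Phi,\mathbb H\Xi\ra=-gD(\rho_z)+g\iint\frac{z(x,y)z(y,x)}{|x-y|}\,dx\,dy .
\]
The function $\rho_z(x)=\int|\gamma(x,y)|^2(v(x)-v(y))\,dy$ is real, and $\int v\rho_z=\nu^2$. Hence $D(\rho_z)\ge4\pi\nu^4/\int|\nabla v|^2$. By Kato's inequality and \eqref{z2}, the exchange integral is at most $C\nu^2/h$ in absolute value. In view of \eqref{nu},
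\begin{equation}\label{off}
|\la\Phi,\mathbb H\Xi\ra|\ge cg\nu^4 .
\end{equation}

The singular value decomposition of $z$ shows that $\|\Xi\|^2\le2\nu^4$, and that the density matrices of the particles and holes in $\Xi$ are
\[
4\big(\nu^2zz^*-(zz^*)^2\big)\qquad\text{and}\qquad4\big(\nu^2z^*z-(z^*z)^2\big).
\]
Normal order $\mathbb H$ with respect to $\Phi$. The constant contributes at most $2\eta N\nu^4$ to $\la\Xi,\mathbb H\Xi\ra$. By \eqref{z1} and \eqref{z2}, the quadratic part contributes at most
\[
4\nu^2\Tr z^*[H_\gamma,z]-4\Tr z^*zz^*[H_\gamma,z]+C\eta\nu^4\le Ch\nu^4 .
\]
Only the quartic terms that preserve the numbers of particles and holes contribute. The term that annihilates and recreates a particle--hole pair is nonpositive, because $\widehat w\ge0$. The others are the interactions $\pm g/|x-y|$ among the four excitations. By Kato's inequality and \eqref{z2}, they contribute at most $Ch^2\nu^4$. Thus
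\[
\la\Xi,\mathbb H\Xi\ra\le(2\eta N+Ch)\nu^4 .
\]

The Cauchy--Schwarz inequality for the nonnegative form $\mathbb H$, together with \eqref{off} and \eqref{nu}, now gives
\[
\eta N(2\eta N+Ch)\ge cg^2\nu^4\ge ch^2 .
\]
Hence $\eta\ge cN^{-4/3}$. The proof of Theorem \ref{thm1} is complete.\qed

\subsection{Proofs of Theorems \ref{thm2} and \ref{thm3}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $N=N_\kappa^\HF$, so that $\kappa_{N+1}^\HF<\kappa\le\kappa_N^\HF$. This $N$ is large when $\kappa$ is small. For $n>N$, both $\kappa_n$ and $\kappa_n^\HFB$ are at most $\kappa_n^\HF<\kappa$. By Theorem \ref{thm1}, both $\kappa_{N-1}$ and $\kappa^\HFB_{N-1}$ exceed $\kappa_N^\HF\ge\kappa$. This proves the inequalities, since the HFB energy at mass $\lambda$ is finite exactly when $\lambda\le\lambda_\kappa^\HFB$ \cite[Proposition 2.1]{LL}.

It also shows that $N_\kappa\ne N_\kappa^\HF$ exactly when $\kappa$ lies in one of the disjoint intervals $(\kappa_N,\kappa_N^\HF]$. Summing \eqref{main1} over $N\gtrsim s^{-3/2}$ gives the bounds on the measure.
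\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By scaling we may take $m=1$. The lower bounds follow from the variational principle. Take the Slater determinant of the first $N$ Dirichlet eigenfunctions of a ball of radius $RN^{1/3}$. Its energy is at most $CN/R^2-c\theta N/R$. So all three ground-state energies are at most $-c_\theta N$.

Lemma \ref{lem:fin}, with $\cS=\R^{3N}$ and $\vartheta=1-\theta$, gives an admissible $\fh$ with $E\le I_{1,\kappa}(N)+\frac1{2N}$. Let $P$ be the projection from Proposition \ref{prop:main}. Since $\kappa\le(1-\theta)\kappa_N^\HF$,
\[
\theta\Tr|p|P-N\le\cE^\HF_{1,\kappa}(P)\le E+C_\theta\fe N^{-1}\Tr|p|P .
\]
It follows that $\Tr|p|P\le C_\theta N$, and then that $I^\HF_{1,\kappa}(N)\le E+C_\theta\fe$. For the HFB theory, apply the same argument to an almost minimizing pair.
\end{proof}

\end{document}
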